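\documentclass[11pt, reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\tr}{tr}

\title{Weak--Strong Uniqueness for the Initial Value Problem in General Relativity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
\label{Intro}

An initial value formulation makes predictions only if the data single out one solution, and whether they do can depend on how rough a solution is allowed to be. For Burgers' equation
\[
\pa_t u+\pa_x(u^2/2)=0,
\]
the only bounded smooth solution with $u(x,0)=0$ is zero, yet there are many bounded weak solutions with the same data. One discards them by imposing an entropy inequality. A weak solution which obeys this inequality agrees with the smooth solution for as long as the latter exists \cite{D79,DP79}, a property known as \emph{weak--strong uniqueness}. Maxwell's theory needs no such extra condition, because its equations are linear and a weak solution can be mollified into a smooth one.

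For Einstein's vacuum equations, the basic result is that of Choquet-Bruhat and Geroch \cite{FB52,CBG69}, which is Theorem 1 of Isenberg's survey \cite{I14}. Smooth data satisfying the constraints have a smooth maximal globally hyperbolic development, and every smooth globally hyperbolic development of the data embeds isometrically in it. The equations, however, make sense for any continuous metric with square integrable first derivatives \cite{GT87}. This is the class of weak solutions used in Christodoulou's version of strong cosmic censorship \cite{Ch09}. One may therefore ask whether smooth data, even Minkowski data, can also evolve into a different spacetime of this rough kind.

We show here that they cannot, provided that ``continuous'' is strengthened to ``Dini continuous''. H\"older continuity with any positive exponent is enough. Such a weak solution is isometric to the smooth one for as long as both exist. We assume no gauge condition, symmetry, curvature bound or energy inequality.

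In Section \ref{Weak} we explain how a weak solution induces initial data. In Section \ref{Main} we state the results and compare them with earlier work. The local part of the proof consists of a gauge construction, given in Section \ref{Gauge}, and an energy estimate, given in Section \ref{Energy}. In Section \ref{Glue} we pass from local to global uniqueness. In Section \ref{Comments} we discuss maximality, show that the Dini condition is sharp for our conclusion, and mention some open problems.

\section{Weak solutions of the Einstein equations and their initial data}
\label{Weak}

We work in spacetime dimension $d\ge3$. Coordinates are $x=(t,\vec x)$, Greek indices run from $0$ to $d-1$, and Latin indices are spatial. We write $e_\mu$ for the coordinate vectors, $\eta$ for the Minkowski metric, $|\cdot|$ for the Euclidean norm of components, and $B_r$ for the Euclidean ball of radius $r$ about the origin. We set
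\[
\cA=C^0\cap H^1_{\rm loc},\qquad \cA^1=C^1\cap H^2_{\rm loc}.
\]
Products, composition with smooth functions, and pullback by $\cA^1$ diffeomorphisms are continuous operations on $\cA$, jointly in their arguments. Inverses and compositions of $\cA^1$ diffeomorphisms are in $\cA^1$.

The Einstein density $\cG^{\mu\nu}[g]=\sqrt{|\det g|}\,G^{\mu\nu}$ has the form $\pa(a(g)\pa g)+b(g)\pa g\,\pa g$, with $a$ and $b$ smooth. Its pairing with a compactly supported symmetric tensor $k_{\mu\nu}$ is
\begin{equation}
\label{weakform}
\cE(g,k)=\int\big(-a(g)\,\pa g\,\pa k+b(g)\,\pa g\,\pa g\,k\big)\,dx,
\end{equation}
which is defined and continuous for $g,k\in\cA$. A Lorentz metric $g\in\cA$ is \emph{weakly vacuum} if $\cE(g,k)=0$ for all smooth $k$, and hence for all $k\in\cA$. Mollification shows that $\cE$ is invariant under $\cA^1$ diffeomorphisms.

The second fundamental form of a hypersurface has no pointwise meaning for such a metric, so we impose it through the weak formulation. Suppose first that $g$ is smooth, that $\{t=0\}$ is spacelike, and that $t$ increases to the future. Let $n$ be the future unit normal, $\gamma$ the induced metric, and $K(X,Y)=g(\nabla_Xn,Y)$. With $\pi^{ab}=K^{ab}-(\tr K)\gamma^{ab}$, define
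\[
\cE_\pm(g,k)=\int_{\pm t>0}\cG^{\mu\nu}k_{\mu\nu}\,dx\ \pm\int_{t=0}\pi^{ab}k_{ab}\,dv_\gamma .
\]

\begin{lemma}
\label{bdry}
The functionals $\cE_\pm$ extend continuously to $g,k\in\cA$, with $\{t=0\}$ spacelike. They depend only on the restrictions of $g$ and $k$ to $\{\pm t\ge0\}$, and $\cE_++\cE_-=\cE$.
\end{lemma}

\begin{proof}
We have $\cG^{\mu\nu}k_{\mu\nu}=\mathcal R_{\mu\nu}\psi^{\mu\nu}$, where $\mathcal R_{\mu\nu}$ is the Ricci tensor and $\psi^{\mu\nu}=\sqrt{|\det g|}\,(k^{\mu\nu}-\frac12g^{\mu\nu}\tr k)$. Integrating by parts over $\{t>0\}$ gives a bulk integral of the type \eqref{weakform}, together with
\[
-\int_{t=0}\big(\Gamma^0_{a\mu}\psi^{a\mu}-\Gamma^a_{a\mu}\psi^{0\mu}\big)\,d\vec x .
\]
By the Gauss and Weingarten formulas, $\Gamma^\alpha_{a\mu}$ equals $n^\alpha K_{a\mu}-n_\mu K_a^\alpha$ plus terms linear in tangential derivatives of $g$. Here $K$ is extended to annihilate $n$. The terms containing $K$ contribute
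\[
n^0(K_{\mu\nu}-n_\mu n_\nu\tr K)\psi^{\mu\nu}=\pi^{ab}k_{ab}\sqrt{\det\gamma}
\]
to the integrand, and so cancel the boundary term in $\cE_+$. Each remaining term has the form
\[
\int_{t=0}f\,\pa_ag_{\mu\nu}\,d\vec x=\int_{t>0}(\pa_af\,\pa_tg_{\mu\nu}-\pa_tf\,\pa_ag_{\mu\nu})\,dx,
\]
with $f$ smooth in $g$ and linear in $k$. This is continuous on $\cA$. The same argument applies to $\cE_-$, and the last assertion follows from the smooth case by continuity.
\end{proof}

We say that a weakly vacuum metric $g$ \emph{induces} smooth data $(\gamma,K)$ on $\{t=0\}$ if its induced metric is $\gamma$ and
\begin{equation}
\label{data}
\cE_\pm(g,k)=\pm\int_{t=0}\pi^{ab}k_{ab}\,dv_\gamma\quad\text{for all }k,
\end{equation}
where $\pi$ is now formed from the prescribed data. For $C^1$ metrics this is the usual notion.

We also need a fact about isometries. If $g,g'\in\cA$ and $\varphi$ is an $\cA^1$ diffeomorphism with $\varphi^*g'=g$, then differentiation gives
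\begin{equation}
\label{Chr}
\pa_\mu\pa_\nu\varphi^\alpha=\Gamma^\beta_{\mu\nu}\pa_\beta\varphi^\alpha-(\Gamma'^{\alpha}_{\beta\sigma}\circ\varphi)\,\pa_\mu\varphi^\beta\pa_\nu\varphi^\sigma .
\end{equation}
If both metrics are smooth, it follows that $\varphi$ is smooth and commutes with the exponential maps. Applying this to $\iota_2\circ\iota_1^{-1}$, we obtain the following \emph{rigidity property}: two $\cA^1$ local isometries $\iota_1,\iota_2$ from a connected open set into a smooth spacetime coincide if they agree to first order at one point.

\section{Weak--strong uniqueness for Einstein's equations}
\label{Main}

We fix smooth data $(\gamma,K)$ which satisfy the vacuum constraints on a connected $(d-1)$-manifold $\Sigma$. No compactness, completeness or asymptotic condition is needed. Let $(\bar M,\bar g)$ be their smooth maximal globally hyperbolic development.

Some terminology is required. A function is \emph{Dini continuous} if it locally has a modulus of continuity $\omega$ with $\int_0^1\omega(r)\,dr/r<\infty$. Causal curves are taken to be locally Lipschitz. Consider a connected Hausdorff $d$-manifold $M$, with an atlas whose transition maps are in $\cA^1$, and a time-oriented Lorentz metric $g$ on $M$. Suppose that $M$ is the union of two closed sets $M^\pm$ with $M^+\cap M^-=\Sigma$. We call $(M,g)$ a \emph{weak gh-development} of the data if:
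\begin{itemize}
\item[(i)] in each chart, $g$ is Dini continuous, lies in $H^1_{\rm loc}$, and is weakly vacuum;
\item[(ii)] each point of $\Sigma$ lies in a chart in which $M^\pm=\{\pm t\ge0\}$, $t$ increases to the future, $\vec x$ restricts to a smooth chart of $\Sigma$, and $g$ induces $(\gamma,K)$;
\item[(iii)] $\Sigma$ is a Cauchy surface, meaning that each inextendible causal curve meets it exactly once.
\end{itemize}

\begin{theorem}[Weak--strong uniqueness]
\label{WS}
Let $(M,g)$ be a weak gh-development of $(\Sigma,\gamma,K)$. There are an open set $U\subset M$ with Cauchy surface $\Sigma$ and an $\cA^1$ isometric embedding $\iota:U\to\bar M$, fixing $\Sigma$ and preserving time orientation, whose graph is closed in $M\times\bar M$. Gluing $M$ to $\bar M$ by $\iota$ produces a weak gh-development which contains both of them.
\end{theorem}

\begin{theorem}[Maximality among weak solutions]
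\label{Max}
Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $(\bar M,\bar g)$ has no proper extension with a continuous metric;
\item[(b)] no future inextendible timelike curve $c$ in $\bar M$ has $J^-(c)\cap\Sigma$ relatively compact, and likewise with future and past interchanged.
\end{itemize}
Then $U=M$. That is, every weak gh-development of the data is $\cA^1$ isometric to an open subset of $(\bar M,\bar g)$.
\end{theorem}

Several features of these results deserve comment. First, the closed graph is the covariant meaning of ``for as long as both exist''. If $p_j\in U$ tends to a point of $\pa U$, then $\iota(p_j)$ leaves every compact subset of $\bar M$. Second, the regularity in (i) holds for Lipschitz metrics and for $W^{1,p}$ metrics with $p>d$. For $d=4$ it holds for metrics in $C^0_tH^s_x\cap C^1_tH^{s-1}_x$ with any $s>3/2$, which is the whole range above scaling. Third, the data are smooth. We do not construct developments of rough data, and we use the smooth theorem of \cite{CBG69} as an input.

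We compare this with earlier work, taking $d=4$. The reduced equations in wave coordinates are well posed in $H^s$ for $s>5/2$ \cite{HKM77}. Planchon and Rodnianski proved local uniqueness up to diffeomorphism at the same regularity; see \cite[Section 4.3]{CGP10} and \cite{P11}. The result closest to ours is that of Chru\'sciel \cite{C13}, who proved the Choquet-Bruhat--Geroch theorem for $H^s$ data and developments with integer $s>5/2$. He also gave a version for $s>3/2$ which is conditional on, among other things, existence and uniqueness in wave coordinates. In particular gauges, the local theory reaches $s>2$ \cite{KR05,ST05,W14} and $L^2$ curvature \cite{KRS15}, while in wave coordinates it fails at $s=2$ \cite{EL17}. Theories which allow square integrable Christoffel symbols assume symmetry \cite{LS15}, or extra regularity along the spheres of a double null foliation \cite{LR17}. These works treat rough data, which we do not. What is new here is the class of competing solutions. We know of no previous uniqueness theorem which covers all $C^1$ developments, even of Minkowski data.

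The heart of the proof is a local statement. The norms $\|\cdot\|_\omega$ which appear in it are defined in Section \ref{Gauge}. Every compactly supported Dini continuous function has one of them finite.

\begin{proposition}[Local uniqueness]
\label{Local}
Near the origin, let $\bar g$ be a smooth vacuum metric with $\bar g(0)=\eta$, and let $g\in\cA$ be weakly vacuum with $g=\bar g$ for $t\le0$. Suppose that $g$ agrees near the origin with a field of finite norm $\|\cdot\|_{\omega_0}$, for some regular modulus $\omega_0$. Then there is an $\cA^1$ diffeomorphism $\Phi$ between neighborhoods of the origin, equal to the identity for $t\le0$, with $\Phi^*g=\bar g$.
\end{proposition}

Wave coordinates lose too much regularity to be used here. We replace them with a gauge which gains a full derivative, as an elliptic gauge does, but which is determined by the past alone. We then obtain the energy balance for $g-\bar g$ from the Bianchi identity of $\bar g$. This step tests the weak equations only against a smooth tensor, which is why no entropy condition is needed.

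Several ingredients are borrowed. The use of a relative energy follows \cite{D79,DP79}. The conservation of the quadratic part of the Einstein tensor is classical, and its value on plane waves is Isaacson's \cite{Is68}. Left inverses with kernels supported in cones go back to Smith \cite{Sm70}, and \cite{IMOT25} gives a general theory. The oscillation spaces and their singular integral estimates are those of Spanne and Peetre \cite{Sp65,Pe66}. The outline of the global argument is that of \cite{CBG69}, as arranged by Sbierski \cite{Sb16}.

\section{A causal gauge condition}
\label{Gauge}

\subsection{Oscillation norms}
A \emph{regular modulus} is a bounded nondecreasing function $\omega:(0,\infty)\to(0,\infty)$ such that $\omega(r)/\sqrt r$ is nonincreasing and $\int_0^1\omega(r)\,dr/r<\infty$. Any bounded nonzero Dini modulus $\omega_1$ is dominated by the regular modulus $\int_1^\infty\omega_1(rs)s^{-3/2}ds$. Given a regular $\omega_0$, there is a regular $\omega$ with $\omega_0(r)/\omega(r)\to0$ as $r\to0$. One takes $\omega=\sum_j\min(\omega_0,c_j)$, with $c_j$ decreasing to zero fast enough.

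For continuous $f$, set
\[
\Osc(f,Q)^2=\frac1{|Q|^2}\int_Q\int_Q|f(x)-f(y)|^2dx\,dy,\qquad
\|f\|_\omega=\sup|f|+\sup_{x,r}\frac{\Osc(f,x+B_r)}{\omega(r)} .
\]
This norm is submultiplicative, is bounded by $C\|f\|_{C^1}$, and is lower semicontinuous under uniform convergence. Composition with a bi-Lipschitz map changes it by a bounded factor. If $Q$ is a convex body, comparing the means of $f$ over the sets $x+2^{-j}(Q-x)$ gives
\begin{equation}
\label{tele}
\sup_{x,y\in Q}|f(x)-f(y)|\le C\sum_{j\ge0}\ \sup_{z\in Q}\Osc\big(f,z+2^{-j}(Q-z)\big).
\end{equation}
In particular, sets which are bounded in $\|\cdot\|_\omega$ are equicontinuous.

\subsection{Localization}
We begin the proof of Proposition \ref{Local}. Replacing the coordinate $t$ by $t+|\vec x|^2$, we have $g=\bar g$ for $t\le|\vec x|^2$. Fix a regular $\omega$ with $\omega_0/\omega\to0$. In this section and the next, constants $c,C$ depend only on $d$, $\omega$ and fixed cutoff functions.

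The metrics with components $g_R(x)=g(Rx)$ and $\bar g_R(x)=\bar g(Rx)$ are again vacuum. Choose a smooth $\theta$, supported in $B_2$ and equal to one on $B_1$, and put
\[
\bar g_1=\eta+\theta(x/10)(\bar g_R-\eta),\qquad g_1=\bar g_1+\theta\,(g_R-\bar g_R).
\]
Note that $g(0)=\eta$, and that $\omega_0(Rr)/\omega(r)\le\omega_0(Rr)/\omega(Rr)$ tends to zero with $R$, uniformly for $r\le1$. So for any $\eps>0$ we can choose $R\le1/8$ with
\[
\|\bar g_1-\eta\|_{C^2}+\|g_1-\eta\|_\omega\le\eps .
\]
The metric $\bar g_1$ is vacuum on $B_{10}$. The metric $g_1$ is weakly vacuum on $B_{10}\cap\{t<R/4\}$, where it equals $g_R$. Their difference is supported in
\[
W=\{R|\vec x|^2\le t\le2,\ |\vec x|\le2+t\}\subset B_5 .
\]
For the cone $\mathcal C=\{|\vec x|\le t\}$, the bound $R\le1/8$ gives $(W+\mathcal C)\cap\{t\le2\}=W$.

\subsection{A left inverse for the Killing operator}
Let $\kappa$ be smooth away from the origin, homogeneous of degree $-d$, supported in $\mathcal C$, and of integral one over the unit sphere. Then $\pa_\nu(x^\mu x^\nu\kappa)=x^\mu\kappa$, and $\pa_\mu(x^\mu\kappa)$ is the Dirac mass. For a compactly supported symmetric tensor $h$, define
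\[
(Sh)_\alpha=\tfrac12\,(x^\mu x^\nu\kappa)*(\pa_\mu h_{\nu\alpha}+\pa_\nu h_{\mu\alpha}-\pa_\alpha h_{\mu\nu}).
\]
We raise and lower the index with $\eta$. If $h=\mathcal L_X\eta$, the last bracket is $2\pa_\mu\pa_\nu X_\alpha$. Hence, for compactly supported $X$,
\begin{equation}
\label{left}
S(\mathcal L_X\eta)=X .
\end{equation}

The operator $S$ is convolution with a kernel, also written $S$, which is homogeneous of degree $1-d$. A dyadic partition of unity gives $S=\sum_{j\in\mathbb Z}S_j$, where $S_j(x)=2^{j(1-d)}S_0(2^{-j}x)$ and $S_0$ is smooth and supported in $\mathcal C\cap\{1/2\le|x|\le2\}$. Consider complex frequencies
\begin{equation}
\label{zeta}
\zeta=\xi-i\lambda\,dt,\qquad \xi\in\mathbb R^d,\quad\lambda\ge0 .
\end{equation}
Since $|e^{-i\zeta\cdot x}|\le1$ on $\mathcal C$, integration by parts gives
\begin{equation}
\label{symb}
|\hat S_j(\zeta)|\le C2^j(1+2^j|\zeta|)^{-2},\qquad\text{so that}\qquad\sum_j|\hat S_j(\zeta)|\le C/|\zeta| .
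\end{equation}
Fix a smooth $\chi(t)$ which equals one for $t\le1$ and zero for $t\ge2$.

\begin{lemma}
\label{Smap}
If $f\in\cA$ is supported in $W$, then so is $\chi Sf$, and
\[
\|\chi Sf\|_{H^2}\le C\|f\|_{H^1},\qquad\|D(\chi Sf)\|_\omega\le C\|f\|_\omega .
\]
\end{lemma}

\begin{proof}
The support statement follows from the property of $W$ noted above. Only points of $\mathcal C$ with $t\le2$ contribute to $\chi Sf$, so we may replace $S$ by the integrable kernel $\sum_{j\le3}S_j$. The first estimate then follows from \eqref{symb}.

The derivatives of $S_j$ have mean zero. Therefore
\[
|\pa S_j*f|\le C\omega(2^j)\|f\|_\omega,\qquad|\pa^2S_j*f|\le C2^{-j}\omega(2^j)\|f\|_\omega .
\]
The first bound is summable over $j\le3$, and gives $\|\chi Sf\|_{C^1}\le C\|f\|_\omega$. Now fix a ball $x+B_r$. By the second bound, the terms with $2^j>r$ contribute at most
\[
C\sum_{2^j>r}r2^{-j}\omega(2^j)\|f\|_\omega\le C\omega(r)\|f\|_\omega
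\]
to the oscillation of $\sum_j\pa S_j*f$. In the other terms we may subtract from $f$ its mean over $x+B_{3r}$, and restrict it to that ball. Their sum is bounded on $L^2$, uniformly in $r$, by \eqref{symb}. So they contribute at most $C\Osc(f,x+B_{3r})\le C\omega(r)\|f\|_\omega$.
\end{proof}

\subsection{Imposing the gauge}

\begin{lemma}
\label{gaugelem}
If $\eps$ is small, there is an $\cA^1$ diffeomorphism $\Phi$ of $\mathbb R^d$, equal to the identity outside $W$, such that $h=\Phi^*g_1-\bar g_1$ satisfies
\begin{equation}
\label{hprop}
h\in H^1,\qquad\operatorname{supp}h\subset W,\qquad\|h\|_\omega\le C\eps,\qquad Sh=0\ \text{ for }t\le1 .
\end{equation}
The metric $\bar g_1+h$ is weakly vacuum on $B_{10}\cap\{t<T\}$, where $T=R/6$.
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the set of $C^1$ vector fields $X$ supported in $W$ with $\|DX\|_\omega\le\delta$ and $\|X\|_{H^2}\le L$, where $\delta\le1/2$. This set is convex, and compact in $C^1$. For $X\in\mathcal X$, the map $\Phi=\mathrm{id}+X$ is a uniformly bi-Lipschitz diffeomorphism. The tensor
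\[
\mathcal N(X)=\Phi^*g_1-\bar g_1-\mathcal L_X\eta=DX^T\eta\,DX+\Phi^*(g_1-\eta)-(\bar g_1-\eta)
\]
is supported in $W$. Put $\mathcal TX=-\chi S\mathcal N(X)$. Lemma \ref{Smap} gives
\[
\|D\mathcal TX\|_\omega\le C(\delta^2+\eps),\qquad\|\mathcal TX\|_{H^2}\le C(\delta+\eps)L+C\big(\|g_1-\eta\|_{H^1}+\eps\big).
\]
Taking $\delta=2C\eps$ with $\eps$ small, and then $L$ large, we have $\mathcal T\mathcal X\subset\mathcal X$. If $X_j\to X$ in $C^1$, then $\mathcal N(X_j)\to\mathcal N(X)$ uniformly. So $\mathcal TX_j\to\mathcal TX$ uniformly, and by compactness in $C^1$.

Schauder's theorem now provides a fixed point $X$. By \eqref{left} it satisfies $X=\chi X-\chi Sh$, which gives the last part of \eqref{hprop}. The other parts follow from $h=\mathcal L_X\eta+\mathcal N(X)$. Finally, $X=0$ for $t\le0$ and $|DX|\le1/2$, so $\Phi$ maps $B_{10}\cap\{t<R/6\}$ into $B_{10}\cap\{t<R/4\}$.
\end{proof}

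\section{The energy estimate}
\label{Energy}

To finish the proof of Proposition \ref{Local}, we show that $h=0$ for $t<T/2$ if $\eps$ is small. We now write $\bar g$ for $\bar g_1$. For $\lambda\ge1$, put $u=e^{-\lambda t}h$ and
\[
E=\int e^{-2\lambda t}\big(|\pa h|^2+\lambda^2|h|^2\big)\,dx .
\]
With $\zeta$ as in \eqref{zeta}, $E$ is comparable to $\int|\zeta|^2|\hat u(\xi)|^2d\xi$. Constants $C_h$ may depend on $h$ and $T$. No constant depends on $\lambda$.

\subsection{Coercivity}
Expand $\cG[\eta+h]=\cG_1h+\cG_2(h)+\cdots$ in powers of $h$, so that $\cG_2(h)=\pa(a'(\eta)h\,\pa h)+b(\eta)\pa h\,\pa h$. Define
\[
\mathcal Q=-\langle\cG_2(h),e^{-2\lambda t}dt^2\rangle,\qquad f=e^{-\lambda t}\cG_1h,\qquad\mathcal I=\langle f,(4\lambda^2-\Delta)^{-1}f\rangle .
\]
Here $\Delta$ is the Euclidean Laplacian of $\mathbb R^d$, and the pairings are taken componentwise.

\begin{lemma}
\label{coer}
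We have $cE\le\mathcal Q+C\mathcal I+C_he^{-2\lambda}$.
\end{lemma}

\begin{proof}
The integrand of $\mathcal Q$ is $e^{-2\lambda t}$ times a constant coefficient combination of $\pa h\,\pa h$ and $\lambda h\,\pa h$. By Plancherel's theorem, $\mathcal Q=(2\pi)^{-d}\int q(\zeta,\hat u(\xi))\,d\xi$. Here $q(\zeta,H)$ is a Hermitian form in the complex symmetric matrix $H$, with coefficients which are homogeneous quadratic polynomials in $(\xi,\lambda)$. For $\lambda=0$, it is twice the average of $-\cG_2^{00}$ on the plane wave $\operatorname{Re}(He^{i\xi\cdot x})$.

Call $H$ \emph{pure gauge} if $H_{\mu\nu}=i(\zeta_\mu Y_\nu+\zeta_\nu Y_\mu)$ for some $Y$, and let $\cG_1(\zeta)$ be the symbol of $\cG_1$. We claim that, for $\zeta\ne0$,
\begin{equation}
\label{claim}
\text{if }\cG_1(\zeta)H=0,\text{ then $H$ is pure gauge or }q(\zeta,H)>0 .
\end{equation}
Since $d\ge3$, the hypothesis says that the linearized Ricci tensor vanishes:
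\[
\zeta^\alpha\zeta_\alpha H_{\mu\nu}=\zeta_\mu V_\nu+\zeta_\nu V_\mu,\qquad V_\nu=\zeta^\mu H_{\mu\nu}-\tfrac12\zeta_\nu\tr H .
\]
If $\zeta^\alpha\zeta_\alpha\ne0$, then $H$ is pure gauge. Otherwise $\xi_0-i\lambda=\pm|\vec\xi|$, so $\lambda=0$, the covector $\zeta=\xi$ is real and null, and $V=0$.

In this second case, put $p=\operatorname{Re}(iHe^{i\xi\cdot x})$, so that $\xi^\mu p_{\mu\nu}=\frac12\xi_\nu\tr p$. The linearized Christoffel symbols of the plane wave are $\Gamma^\alpha_{\mu\nu}=\frac12(\xi_\mu p_\nu^\alpha+\xi_\nu p_\mu^\alpha-\xi^\alpha p_{\mu\nu})$. The divergence terms in the Ricci tensor average to zero, so its quadratic part has the same average as
\[
\Gamma^\alpha_{\alpha\beta}\Gamma^\beta_{\mu\nu}-\Gamma^\alpha_{\nu\beta}\Gamma^\beta_{\mu\alpha}
=\tfrac14\xi_\mu\xi_\nu(\tr p)^2-\tfrac14\xi_\mu\xi_\nu\big(p_{\alpha\beta}p^{\alpha\beta}+\tfrac12(\tr p)^2\big).
\]
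This tensor is trace-free. Choose a null frame $L,\underline L,Z_1,\dots,Z_{d-2}$ with $L^\mu=\xi^\mu$ and $\eta(L,\underline L)=-1$, and let the indices $i,j$ refer to the orthonormal vectors $Z_i$. The condition on $p$ gives $p_{LL}=p_{Li}=0$ and $p_{L\underline L}=-\frac12\tr p$. Hence $p_{\alpha\beta}p^{\alpha\beta}=\frac12(\tr p)^2+\sum p_{ij}^2$, and
\[
q(\xi,H)=\tfrac14\xi_0^2\sum_{i,j}|H_{ij}|^2 .
\]
If this is zero, then $H$ vanishes on pairs of vectors in $\ker\xi$, and so is pure gauge. This proves \eqref{claim}.

Now consider the triples $(\zeta,H,\sigma)$ in which $|\zeta|=|H|=1$, and $\sigma$ is a linear map, bounded by the constant in \eqref{symb}, which sends $i(\zeta_\mu Y_\nu+\zeta_\nu Y_\mu)$ to $Y$ for every $Y$. They form a compact set. On the subset where $\cG_1(\zeta)H=0$ and $\sigma H=0$, the matrix $H$ is not pure gauge, and so $q>0$. It follows that $q+C(|\cG_1(\zeta)H|^2+|\sigma H|^2)\ge c>0$ on the whole set, for some $c$ and $C$. By \eqref{left} and \eqref{symb}, we may apply this at $\zeta/|\zeta|$ with $\sigma=|\zeta|\hat S(\zeta)$, obtaining
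\[
c|\zeta|^2|H|^2\le q(\zeta,H)+C|\zeta|^{-2}|\cG_1(\zeta)H|^2+C|\zeta|^4|\hat S(\zeta)H|^2 .
\]
We set $H=\hat u(\xi)$ and integrate. The second term on the right gives at most $C\mathcal I$. The third gives $C\int e^{-2\lambda t}|\pa^2Sh|^2dx$. This integral is finite for $\lambda=1$ by \eqref{symb}, and its integrand vanishes for $t<1$. It is therefore at most $C_he^{-2\lambda}$.
\end{proof}

\subsection{Two uses of the field equations}
For $k\in\cA$ and $0\le s\le1$, let
\[
F_k(s)=\cE(\bar g+sh,k)-\cE(\bar g,k).
\]
This is an integral over $W$. We may therefore cut $k$ off outside a neighborhood of $W$ so that it is supported in $B_{10}$, and we do so without comment. If $k$ is also supported in $\{t<T\}$, then $F_k(1)=0$. Using a cutoff in time, we conclude that for every $k$,
\begin{equation}
\label{tail}
|F_k(1)|\le C_h\Big(\sup_{W'}|k|+\|\pa k\|_{L^2(W')}\Big),\qquad W'=W\cap\{t\ge T/2\}.
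\end{equation}

Write $g_s=\bar g+sh$. Differentiating \eqref{weakform}, with coefficients evaluated at $g_s$, gives
\begin{align*}
F_k'(s)&=\int-(a\,\pa h+a'h\,\pa g_s)\,\pa k+(2b\,\pa h\,\pa g_s+b'h\,\pa g_s\pa g_s)\,k,\\
F_k''(s)&=\int-(2a'h\,\pa h+a''hh\,\pa g_s)\,\pa k+(2b\,\pa h\,\pa h+4b'h\,\pa h\,\pa g_s+b''hh\,\pa g_s\pa g_s)\,k .
\end{align*}
We have $|h|+|g_s-\eta|\le C\eps$ and $|\pa g_s|\le\eps+|\pa h|$. Taylor's formula thus yields
\begin{equation}
\label{T1}
|F_k(1)-\langle\cG_1h,k\rangle|\le C\eps\int(|h|+|\pa h|)(|k|+|\pa k|)+C\int|\pa h|^2|k|
\end{equation}
and
\begin{equation}
\label{T2}
|F_k(1)-F_k'(0)-\langle\cG_2(h),k\rangle|\le C\eps\int\Big(|h|(|h|+|\pa h|)|\pa k|+(|h|^2+|\pa h|^2)|k|\Big).
\end{equation}

\begin{lemma}
\label{Qlem}
We have $|\mathcal Q|\le C\eps E+C_h\lambda e^{-\lambda T}$.
\end{lemma}

\begin{proof}
Let $Z$ be a smooth one-form supported in $B_{10}$ and equal to $-(2\lambda)^{-1}e^{-2\lambda t}dt$ near $W$. Take $k_{\mu\nu}=\bar\nabla_{(\mu}Z_{\nu)}$. If $h$ were smooth, the contracted Bianchi identity would give
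\[
\int\cG^{\mu\nu}[g_s]\,\nabla^{g_s}_\mu Z_\nu\,dx=0\quad\text{for all small }s .
\]
Since $\cG[\bar g]=0$ on $B_{10}$, the derivative of this identity at $s=0$ is $F_k'(0)=0$. As $F_k'(0)$ is a continuous linear functional of $h\in H^1$, it vanishes for our $h$ as well.

Near $W$ we have
\[
k_{\mu\nu}=e^{-2\lambda t}\big(\delta^0_\mu\delta^0_\nu+(2\lambda)^{-1}\bar\Gamma^0_{\mu\nu}\big),
\]
so $\lambda|k|+|\pa k|\le C\lambda e^{-2\lambda t}$. The difference $k-e^{-2\lambda t}dt^2$ obeys the same bound with an extra factor $\eps$. Hence both $|\mathcal Q+\langle\cG_2(h),k\rangle|$ and the right side of \eqref{T2} are at most $C\eps E$. Finally, \eqref{tail} gives $|F_k(1)|\le C_h\lambda e^{-\lambda T}$.
\end{proof}

The terms $\pa h\,\pa h$ in the field equations are only integrable. To estimate $\mathcal I$ we therefore need a pointwise bound on the test field, and the Dini condition supplies one.

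\begin{lemma}
\label{Ilem}
We have $\mathcal I\le C\eps E+C_h\big(e^{-\lambda T}+e^{-\lambda T/2}E^{1/2}\big)$.
\end{lemma}

\begin{proof}
Put $v=(4\lambda^2-\Delta)^{-1}f$ and $k=e^{-\lambda t}v$. Then
\[
\mathcal I=\langle\cG_1h,k\rangle=\int\big(|\pa v|^2+4\lambda^2|v|^2\big)\le CE,
\]
where the last step is Plancherel's theorem. Consequently
\begin{equation}
\label{kH1}
\int e^{2\lambda t}(|k|^2+|\pa k|^2)\le CE .
\end{equation}

Let $m$ be $e^t$ times the decaying fundamental solution of $4-\Delta$. For $l\le2$, we have $|\pa^lm|\le C|x|^{2-d-l}$ for $|x|\le1$, and $|\pa^lm|\le Ce^{-|x|}$ for $|x|\ge1$. Moreover,
\[
e^{\lambda t}v=\big(\lambda^{d-2}m(\lambda\,\cdot)\big)*\cG_1h .
\]
Split $m$ into a smooth decaying part and dyadic pieces supported where $|x|\sim2^j$, $j\le0$. Move the two derivatives in $\cG_1$ onto these kernels. The smooth part contributes at most $C\sup|h|$. The differentiated $j$th kernel has mean zero, is bounded by $C(2^j/\lambda)^{-d}$, and is supported in a ball of radius $C2^j/\lambda$. It contributes at most $C\omega(2^j/\lambda)\|h\|_\omega\le C\omega(2^j)\|h\|_\omega$. The series thus converges uniformly, $k$ is continuous, and
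\begin{equation}
\label{ksup}
|k|\le C\eps\,e^{-2\lambda t}.
\end{equation}
In particular $k\in\cA$. By \eqref{kH1} and \eqref{ksup}, the right side of \eqref{T1} is at most $C\eps E$. The same two bounds, inserted in \eqref{tail}, give $|F_k(1)|\le C_h(e^{-\lambda T}+e^{-\lambda T/2}E^{1/2})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Local}]
Lemmas \ref{coer}--\ref{Ilem} give
\[
cE\le C\eps E+C_h\big(\lambda e^{-\lambda T}+e^{-\lambda T/2}E^{1/2}\big).
\]
The constants $c$ and $C$ do not depend on $R$, so we may fix $\eps$ with $C\eps\le c/2$ before choosing $R$. Then $E\le C_h\lambda e^{-\lambda T}$. For $T'<T/2$, it follows that
\[
\int_{t<T'}|h|^2\le C_h\lambda\,e^{-\lambda(T-2T')}\longrightarrow0\qquad\text{as }\lambda\to\infty .
\]
So $\Phi^*g_R=\bar g_R$ near the origin, and $\Phi$ is the identity for $t\le R|\vec x|^2$. Undoing the scaling and the change of time coordinate completes the proof.
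\end{proof}

\section{Gluing the local isometries}
\label{Glue}

We now prove Theorem \ref{WS}. In $\bar M$ we use smooth causality theory \cite{O83} and a smooth time function $\bar t$ with timelike gradient \cite{BS05}. In $M$ we need only one global fact:
\begin{equation}
\label{cpt}
\text{if $\mathcal K\subset M^+$ is compact, then $J^-(\mathcal K)\cap M^+$ is relatively compact.}
\end{equation}
If this failed, there would be past directed causal curves in $M^+$, starting in $\mathcal K$, with unbounded lengths in a complete Riemannian metric. The limit curve theorem, which holds for continuous metrics \cite[Theorem 1.6]{CG12}, would give a past inextendible causal curve in $M^+$. This contradicts (iii), since by (ii) future directed causal curves cross $\Sigma$ only from $M^-$ to $M^+$.

\subsection{The largest common region}
Call an open set $V$ \emph{saturated} if it contains every causal curve which joins one of its points to $\Sigma$. Call $(V,\iota)$ \emph{admissible} if $V\subset M$ is saturated and $\iota:V\to\bar M$ is an $\cA^1$ local isometry which preserves time orientation and fixes $V\cap\Sigma$.

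\begin{lemma}
\label{start}
Every point of $\Sigma$ lies in the domain of an admissible pair.
\end{lemma}

\begin{proof}
Take a chart as in (ii), centered at the point, with $\gamma_{ab}(0)=\delta_{ab}$. Write $\bar g$ in Gaussian coordinates based on the same chart of $\Sigma$. We first match the lapse and shift of the two metrics on $\Sigma$. The future $g$-unit normal $n$ to the level sets of $t$ is Dini continuous and lies in $H^1_{\rm loc}$. For a smooth $\rho$ of integral one supported in $B_{1/2}$, define
\[
\Psi(x)=(0,\vec x)+t\int n(x+ty)\rho(y)\,dy .
\]
Integration by parts in $y$ shows that $\pa_\mu$ of the last term is
\[
\int n(x+ty)\big[\delta^0_\mu\rho-\pa_\mu\rho-\delta^0_\mu\,\pa_\nu(y^\nu\rho)\big](y)\,dy .
\]
The linear maps $x\mapsto x+ty$ are uniformly invertible. So $D\Psi$ is Dini continuous and lies in $H^1_{\rm loc}$. On $\Sigma$, the map $\Psi$ is the identity and $\pa_t\Psi=n$. Thus $\Psi$ is a local $\cA^1$ diffeomorphism, and $\Psi^*g=-dt^2+\gamma=\bar g$ at the points of $\Sigma$.

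Mollifying $n$ approximates $\Psi$ in $\cA^1$ by smooth diffeomorphisms which fix $\Sigma$ and preserve its sides. By Lemma \ref{bdry}, $\Psi^*g$ therefore satisfies \eqref{data}, as does $\bar g$. Consider the metric equal to $\Psi^*g$ for $t\ge0$ and to $\bar g$ for $t\le0$. It is Dini continuous and lies in $H^1_{\rm loc}$. It is weakly vacuum, because $\cE=\cE_++\cE_-$ and the two terms cancel.

Proposition \ref{Local} gives a map $\Phi_+$ for this metric, equal to the identity for $t\le0$. Reversing time gives a map $\Phi_-$, equal to the identity for $t\ge0$. Then $\Phi=\Phi_++\Phi_--\mathrm{id}$ satisfies $(\Psi\circ\Phi)^*g=\bar g$ near the origin. Restrict $\Psi\circ\Phi$ to a lens
\begin{equation}
\label{lens}
\{|t|+|\vec x|/2<r\}
\end{equation}
on which the coordinate speed of light for $\bar g$ is less than $2$. The function $|t|+|\vec x|/2$ decreases along causal curves running toward $\{t=0\}$. So the image of the lens is saturated, and $(\Psi\circ\Phi)^{-1}$ is the required map.
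\end{proof}

The intersection of two saturated sets is saturated, so each of its components meets $\Sigma$. Two admissible maps agree to first order on $\Sigma$. By rigidity they agree wherever both are defined. The union $(U,\iota)$ of all admissible pairs is therefore admissible, and $U\supset\Sigma$.

With the smooth structure pulled back by $\iota$, the set $U$ is a smooth globally hyperbolic development of the data. By \cite{CBG69} it embeds in $\bar M$, and by rigidity this embedding is $\iota$. The image $\bar U=\iota(U)$ has $\Sigma$ as a Cauchy surface, and so is saturated in $\bar M$.

Call $q\in\pa U$ and $\bar q\in\bar M$ \emph{partners} if there are $p_j\in U$ with $p_j\to q$ and $\iota(p_j)\to\bar q$. In that case $\bar q\in\pa\bar U$. We must show that there are no partners, and by symmetry we may work in $M^+$.

\subsection{The isometry near a boundary point}
The difficulty is that $D\iota$ might degenerate through unbounded boosts as one approaches $q$. Sbierski \cite{Sb22} has excluded this for two Lipschitz extensions of a spacetime, and has shown that it can occur for two H\"older extensions. We exclude it by using the smoothness of $\bar g$ together with Korn's inequality.

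\begin{lemma}
\label{Korn}
Let $Q$ be a convex body. There are $\delta_0>0$ and $C$, unchanged by translating and dilating $Q$, with the following property. Suppose that $\varphi\in C^1(Q)$ and continuous symmetric matrix fields $m,m'$ satisfy $D\varphi^Tm'D\varphi=m$, $|D\varphi-I|\le\delta_0$ and $|m'-\eta|\le\delta_0$. Then
\[
\Osc(D\varphi,Q)\le C\big(\Osc(m,Q)+\Osc(m',Q)\big).
\]
\end{lemma}

\begin{proof}
For $B=D\varphi(x)-D\varphi(y)$, subtracting the equations at $x$ and $y$ gives
\[
|\eta B+B^T\eta|\le|m(x)-m(y)|+C|m'(x)-m'(y)|+C\delta_0|B| .
\]
Korn's inequality states that $\Osc(DY,Q)\le C\Osc(DY+DY^T,Q)$ for every $Y\in H^1(Q;\mathbb R^d)$. We apply it to $Y=\eta\varphi$ and absorb the last term.
\end{proof}

\begin{lemma}
\label{limit}
If $q\in M^+$ and $\bar q$ are partners, then $\iota^{-1}(\bar y)\to q$ as $\bar y\to\bar q$ in $\bar U$, and $D\iota^{-1}(\bar y)$ tends to a linear isometry.
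\end{lemma}

\begin{proof}
Center a chart at $q$, with $g(0)=\eta$ and $e_0$ future directed. Let $\omega$ be a regular modulus of continuity for $g$ there. Put $\ell(x)=|D\iota(x)|$, using a fixed Riemannian metric on $\bar M$, and let
\[
P=\{-1\le t\le-2|\vec x|\}.
\]
Since $U$ is saturated, $y+rP\subset U$ whenever $y\in U$ and $|y|,r$ are small. Take $y=p_j$, where $p_j\to q$ and $\iota(p_j)\to\bar q$. We find that for small $s>0$ the \emph{axis points} $x_s=-se_0$ lie in $U$, and that their images lie in the compact set $J^-(\bar q)\cap\bar M^+$.

\emph{Step 1: normal coordinates in a boosted frame.} Let $x$ be an axis point, and write $A=D\iota(x)$ and $\ell=\ell(x)$. The map $\psi(z)=\exp_{\iota(x)}(Az)$ is a diffeomorphism on $|z|<c/\ell$. We claim that $\hat g=\psi^*\bar g$ satisfies there, uniformly in $x$,
\begin{equation}
\label{normal}
\hat g(0)=g(x),\qquad|\pa\hat g|\le C\ell .
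\end{equation}
Up to factors which are bounded together with their inverses, $A$ is a Lorentz matrix. The singular values of a Lorentz matrix are $\beta,1,\dots,1,\beta^{-1}$. Hence $|Ae_\mu\wedge Ae_\nu|\le C\ell$. Transport the frame $Ae_\mu$ in parallel along radial geodesics. The curvature tensor is a bilinear form on bivectors, so its components in this frame are $O(\ell^2)$, and their $z$-derivatives are $O(\ell^3)$.

Along $s\mapsto\psi(sz)$, the Jacobi equation thus reads $J''=\mathcal M(s,z)J$, with $|\mathcal M|\le C$ and $|\pa_z\mathcal M|\le C\ell$. For the matrix solution with $J(0)=0$ and $J'(0)=I$, we have $\hat g(z)=J(1)^Tg(x)J(1)$. Gronwall's inequality gives \eqref{normal}.

\emph{Step 2: comparison on a cone.} We claim that for each $0<\delta\le\min(\delta_0,1/2)$ there is $\rho>0$ with the following property. If $P'=y+rP\subset U\cap B_\rho$ contains the axis point $x$, and $r\ell(x)\le\rho$, then on $P'$
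\begin{equation}
\label{compare}
\iota=\exp_{\iota(x)}(A\varphi),\qquad\varphi(x)=0,\qquad|D\varphi-I|\le\delta .
\end{equation}
Near $x$ this holds with $\varphi=\psi^{-1}\circ\iota$, because $D\varphi(x)=I$. Suppose that it holds on $P_s=x+s(P'-x)$, where $s\le1$. There $|\varphi|\le Cr\le c/(2\ell)$, if $\rho$ is small. By \eqref{normal}, Lemma \ref{Korn} applies with $m=g$ and $m'=\hat g\circ\varphi$ on each copy $z+r'P\subset P_s$. It bounds the oscillation of $D\varphi$ there by $C(\omega(r')+\ell r')$. By \eqref{tele},
\[
|D\varphi-I|\le C\sum_{j\ge0}\omega(2^{-j}r)+C\ell r\le\delta/2\qquad\text{on }P_s,
\]
again if $\rho$ is small. The claim follows by continuity in $s$.

\emph{Step 3: a bound on the axis.} The vectors $A(e_0\pm\frac12e_a)$ are future causal and are based in a compact set. Their norms are therefore at most $C\,d\bar t(A(e_0\pm\frac12e_a))\le2C\,d\bar t(Ae_0)$. So $\ell(x_s)\le-C\frac{d}{ds}\bar t(\iota(x_s))$, and $\ell(x_s)$ is integrable near $s=0$.

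Suppose that $\ell(x_{s_j})\to\infty$ with $s_j\to0$. Fix a small $\delta$, and apply \eqref{compare} with $x=y=x_{s_j}$ and $r=r_j=\rho/\ell(x_{s_j})$. It gives $\ell\ge c\,\ell(x_{s_j})$ on $P'$, and hence
\[
\int_{s_j}^{s_j+r_j}\ell(x_s)\,ds\ge c\rho .
\]
Since $r_j\to0$, this contradicts integrability. Thus $\ell(x_s)\le L$ for small $s$.

\emph{Step 4: existence of the limits.} If $y\in U\cap B_{r/10}$, then $y+rP$ contains $x=x_{r/2}$. For fixed $\delta$ and small $r$, \eqref{compare} shows that $\iota(y)$ is within distance $CLr$ of $\iota(x)$. This applies in particular to $y=p_j$ for large $j$. So $\iota(y)\to\bar q$ as $y\to0$ in $U$. In a chart at $\bar q$, \eqref{compare} also gives
\[
|D\iota(y)-D\iota(x)|\le CL(\delta+Lr).
\]
As $\delta$ is arbitrary, $D\iota(y)$ has a limit, which is a linear isometry. In particular, $(D\iota)^{-1}$ is bounded on $U\cap B_{r_0}$ for some $r_0$.

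Finally, center the chart at $\bar q$ with $\bar g(0)=\eta$ and $e_0$ future directed. Since $\bar U$ is saturated, any two points of $\bar U\cap B_r$ are joined in $\bar U$ by two straight timelike segments through $-10re_0$. Join $\iota(p_j)$ to $\bar y$ in this way. The preimage of the path has length at most $Cr$ while it remains in $B_{r_0}$. For small $r$ and large $j$, it therefore never leaves that ball. Letting $j\to\infty$ gives $|\iota^{-1}(\bar y)|\le Cr$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{WS}}
Suppose that $p\in M^+$ and $\bar p$ are partners, with $p_j\to p$ and $\iota(p_j)\to\bar p$. The set $\bar F=\bar M^+\setminus\bar U$ is closed, is disjoint from $\Sigma$, and contains its own causal future.

We first find partners at which the boundary is touched by a spacelike hypersurface. Let $\bar q$ minimize $\bar t$ on the compact set $J^-(\bar p)\cap\bar F$. Then $J^-(\bar q)\cap\bar F=\{\bar q\}$. Any $\bar y\in I^-(\bar q)\cap\bar M^+$ lies in $I^-(\iota(p_j))$ for large $j$. Hence $\bar y\in\bar U$ and $\iota^{-1}(\bar y)\in J^-(p_j)\cap M^+$. Letting $\bar y\to\bar q$ and using \eqref{cpt}, we see that $\bar q$ has a partner. By Lemma \ref{limit}, $\bar q$ has a convex normal neighborhood $\bar O\subset\bar M^+$ such that $\iota^{-1}(\bar U\cap\bar O)$ is relatively compact. So every point of $\pa\bar U\cap\bar O$ has a partner.

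As $\bar o$ descends to $\bar q$ along a timelike curve, the compact sets $J^-(\bar o)\cap\bar F$ decrease to $\{\bar q\}$. Fix $\bar o$ so that this set lies in $\bar O$. Causal curves from this set to $\bar o$ remain in it. The proper time $\tau$ to $\bar o$, measured along geodesics in $\bar O$, is thus defined on the set, and attains a positive maximum at some point $\bar q'$. Near $\bar q'$, the level set $\{\tau=\tau(\bar q')\}$ is smooth and spacelike, and its past side lies in $\bar U$. In particular $\bar q'\in\pa\bar U$, and it has a partner $q'$.

We next extend the isometry across $\bar q'$. Choose a smooth chart centered at $\bar q'$, with $\bar g(0)=\eta$, in which the past side of this level set is $\{t<0\}$. Write $\varphi=\iota^{-1}$. By Lemma \ref{limit}, we can make an affine change of chart at $q'$ so that $\varphi\to0$ and $D\varphi\to I$ at the origin. Then $g(0)=\eta$. Let $\omega$ be a regular modulus of continuity for $g$ in this chart. Lemma \ref{Korn}, with $m=\bar g$ and $m'=g\circ\varphi$, gives
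\[
\Osc(D\varphi,Q)\le C\omega(r)
\]
for all cubes $Q\subset\{t<0\}$ of side $r$ near the origin. By \eqref{tele}, $\varphi$ is $C^1$ up to $t=0$. By \eqref{Chr}, it is $H^2$ up to $t=0$. Extend it by reflection, setting
\[
\Theta=\varphi\quad\text{for }t\le0,\qquad\Theta(t,\vec x)=3\varphi(-t,\vec x)-2\varphi(-2t,\vec x)\quad\text{for }t>0 .
\]
This is an $\cA^1$ diffeomorphism near the origin. Each $\pa_\mu\Theta$ is a combination of values of $\pa_\mu\varphi$ with coefficients summing to one. For a ball of radius $r$ which meets $\{t=0\}$, all of these values come from one cube of side $Cr$ in $\{t\le0\}$. For other balls, each term can be treated separately. So $D\Theta$ has oscillation at most $C\omega(r)$ on balls of radius $r$.

Proposition \ref{Local} now applies to $\Theta^*g$. It yields an isometry $\varphi'=\Theta\circ\Phi$ from a lens \eqref{lens} onto a neighborhood $V\subset M^+\setminus\Sigma$ of $q'$, with $\varphi'=\iota^{-1}$ for $t<0$. A past directed causal curve which starts in $V$ must enter $\varphi'(\{t<0\})\subset U$ before it can leave $V$. Hence $U\cup V$ is saturated, and every component of $U\cap V$ meets $\varphi'(\{t<0\})$. By rigidity, $\iota$ and $(\varphi')^{-1}$ agree on $U\cap V$. They combine into an admissible pair whose domain contains $q'$. This contradicts $q'\notin U$, so the graph of $\iota$ is closed.

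It follows that $\hat M=M\cup_\iota\bar M$ is Hausdorff. With the union of the two atlases, it satisfies (i) and (ii). An inextendible causal curve in $\hat M$ contains an inextendible causal curve of $M$ or of $\bar M$, and so meets $\Sigma$. It does so only once, because it can cross only from $\hat M^-$ to $\hat M^+$. This proves (iii). \qed

\section{Comments on maximality and on the Dini condition}
\label{Comments}

\begin{proof}[Proof of Theorem \ref{Max}]
Suppose that $U\ne M$. Then $\hat M$ is a connected $C^1$ manifold with a continuous metric, and $\bar M$ is a proper open subset of it. A compatible smooth structure on an open subset of a $C^1$ manifold extends to the whole manifold; see the proof of Theorem 2.9 in \cite[Chapter 2]{Hi76}. So (a) fails.

Next take $q\in\pa U$, say in $M^+$. As in the proof of Lemma \ref{limit}, a short timelike segment $\sigma$ ending at $q$ lies in $U$, apart from its endpoint. Since the graph of $\iota$ is closed, $c=\iota(\sigma\setminus\{q\})$ is future inextendible in $\bar M$. Since $\bar U$ is saturated, $J^-(c)\cap\Sigma$ is contained in $J^-(\sigma)\cap\Sigma$, which is relatively compact by \eqref{cpt}. So (b) fails.
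\end{proof}

We note two applications.
\begin{enumerate}
\item \emph{Complete spacetimes:} A smooth, globally hyperbolic, timelike geodesically complete spacetime satisfies (a) \cite{GLS18}. So every weak gh-development of Minkowski data is an open subset of Minkowski spacetime. The corresponding statement holds for the smooth perturbations of these data treated by Christodoulou and Klainerman \cite{CK93}.
\item \emph{The Schwarzschild spacetime:} The maximal analytic Schwarzschild spacetime satisfies (a) \cite{Sb18}. It therefore contains every weak gh-development of the data on any of its smooth spacelike Cauchy surfaces.
\end{enumerate}

The Dini condition cannot be replaced by a weaker modulus of continuity. Our example is a Lorentzian version of the spiral maps familiar from the regularity theory of Riemannian isometries (compare \cite{CH70}).

\begin{proposition}[Sharpness]
Let $\omega$ be a concave modulus of continuity with $\int_0^1\omega(r)\,dr/r=\infty$. There is a development of Minkowski data which satisfies (i)--(iii), except that its metric has modulus of continuity $C\omega$ in place of a Dini modulus, and for which the conclusions of Theorems \ref{WS} and \ref{Max} fail.
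\end{proposition}

\begin{proof}
Mollifying $\omega$ in the variable $\log r$, cutting off, and multiplying by a small constant, we obtain a smooth $\mu\ge0$ on $(0,\infty)$ which vanishes for $r\ge1$ and satisfies
\[
\mu+r|\mu'|\le\eps\omega,\qquad\int_0^1\mu(r)\,dr/r=\infty .
\]
Let $B$ generate a boost, put $\alpha(r)=\int_r^\infty\mu(s)\,ds/s$, and define $\Phi(x)=e^{\alpha(|x|)B}x$ for $x\ne0$. Then
\[
D\Phi=e^{\alpha B}N,\qquad N=I-\mu(|x|)\,B\,xx^T/|x|^2 .
\]
The metric $g=\Phi^*\eta=N^T\eta N$ satisfies $|g-\eta|+|x||\pa g|\le C\eps\omega(|x|)$, and equals $\eta$ outside $B_1$. With $g(0)=\eta$, it has modulus of continuity $C\omega$, and it lies in $H^1_{\rm loc}$ because $d\ge3$. It is flat away from the origin. For smooth $k$ we have $\cE(g,\theta(\cdot/r)k)\to0$ as $r\to0$, so $g$ is weakly vacuum on $\mathbb R^d$. For small $\eps$, the surface $\Sigma=\{t=-2\}$ is a Cauchy surface carrying Minkowski data.

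By rigidity, an embedding as in Theorem \ref{Max} would equal $\Phi$ away from the origin. This is impossible, since $D\Phi$ is unbounded. The conclusion of Theorem \ref{WS} fails too, because deducing Theorem \ref{Max} from it used only the continuity of $g$.
\end{proof}

This example is a singular change of coordinates rather than a new gravitational field. It leaves open whether weak solutions which are merely continuous and in $H^1_{\rm loc}$ are unique up to some class of non-Lipschitz maps.

We have also not shown that $U=M$ for all data. By Theorem \ref{Max}(b), a weak gh-development can go beyond the smooth one only if the smooth evolution breaks down along a curve whose past meets $\Sigma$ in a relatively compact set, or the time reverse occurs. Whether the metric can remain Dini continuous and in $H^1_{\rm loc}$ through such a breakdown is a question about singularity formation, which our estimates do not decide.

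\end{document}
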